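\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\tG}{\widetilde{G}}
\newcommand{\tZ}{\widetilde{Z}}
\newcommand{\tGa}{\widetilde{\Gamma}}
\newcommand{\tE}{\widetilde{E}}
\newcommand{\da}{d_{\fa}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\eps}{\epsilon}
\newcommand{\norm}[1]{\lVert#1\rVert}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}

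\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Local rigidity on arbitrary quotients]{Local rigidity of parabolic algebraic actions\\ on arbitrary quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove $C^\infty$ local rigidity for a class of abelian algebraic actions, including parabolic ones, on quotients of semisimple Lie groups by lattices that need not be cocompact. An example is the action of a unipotent block of size $p\times q$, $p,q\geq2$, on $SL(p+q,\ZZ)\backslash SL(p+q,\RR)$. In fact we classify the small perturbations on the quotient by an arbitrary discrete subgroup, with constants that do not depend on the subgroup. The only obstruction to rigidity is a holonomy with values in the centralizer of the action.
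\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Abelian algebraic actions}
Let $G$ be a connected semisimple Lie group with finite center and Lie algebra $\g$. Let $\Gamma\subset G$ be a discrete subgroup and put $\cX=\Gamma\backslash G$. We view elements of $\g$ as left invariant vector fields on $G$ and on $\cX$. An abelian subalgebra $\fa\subset\g$ generates an action $\alpha_\fa$ of the vector group $\fa$ on $\cX$ by right translations. (Inversion turns it into the action by left translations on $G/\Gamma$.) If $\fa\neq0$ consists of nilpotent elements, the action is \emph{parabolic}: it has no nonzero Lyapunov exponent.

\subsection{Rigidity of actions and related notions}
A \emph{perturbation} of $\alpha_\fa$ is a linear map $\tE$ from $\fa$ to the smooth vector fields on $\cX$ whose values commute. In the left invariant frame it is given by a function $\Psi:\cX\to\Hom(\fa,\g)$, and $\alpha_\fa$ corresponds to the inclusion $\iota:\fa\to\g$. All $C^r$ norms are supremum norms of left invariant derivatives. We always assume that $\norm{\Psi}_{C^r}<\infty$ for every $r$, which is automatic if $\cX$ is compact. No decay at infinity is assumed.

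The action $\alpha_\fa$ is \emph{$C^{\infty,\ell,\infty}$ locally rigid} if, whenever $\norm{\Psi-\iota}_{C^\ell}$ is small enough, there are a $C^\infty$ diffeomorphism $F$ of $\cX$ and $T\in GL(\fa)$ with $F^*\tE(E)=TE$ for all $E\in\fa$. We abbreviate this equation to $F^*\tE=T$.

We use two algebraic conditions, both modelled on \cite{W}.

\begin{definition}
An element of $\g$ is \emph{full} if its component in every simple ideal is nonzero. Elements $u,v$ form a \emph{full friendly pair} if both are full and there are $\mathfrak{sl}(2,\RR)$-triples $(u,X_1,\bar u)$ and $(v,X_2,\bar v)$ spanning commuting subalgebras $\fs_1$ and $\fs_2$.

We call $\fa$ \emph{geometrically stable} if its Lie algebra cocycles satisfy
\begin{equation}\label{eq:stable}
Z^1(\fa,\g)=B^1(\fa,\g)+\Hom(\fa,\fa).
\end{equation}
\end{definition}

Condition \eqref{eq:stable} says that, to first order, the only algebraic deformations of $\alpha_\fa$ are conjugations and linear time changes. Geometric stability in the sense of \cite{W} implies it: apply that condition to $\iota+tq$ with $q\in Z^1(\fa,\g)$, and let $t\to0$.

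\subsection{History and motivation}
Local rigidity of higher rank abelian actions was proved for Anosov actions by Katok and Spatzier \cite{KS2}. For partially hyperbolic actions it was obtained by a KAM method \cite{DK} and by a geometric method; see \cite{VW} and the references there. For parabolic actions on tori and nilmanifolds, weaker forms of rigidity appear in \cite{D,DT,DFS}.

The closest work to ours is that of Wang \cite{W}, who proved the first strong local rigidity theorems for parabolic actions. By \cite[Theorem 1.2]{W}, $\alpha_\fa$ is locally rigid if $G=SL(n,\RR)$ with $n\geq6$, $\Gamma$ is a cocompact lattice, and $\fa$ is geometrically stable and contains the root spaces of three pairwise strongly orthogonal roots. There is a companion theorem for cocompact irreducible lattices in products.

The linear problem is understood more widely. Building on Flaminio and Forni \cite{FF}, Mieczkowski \cite{M} and Ram\'irez \cite{R} proved cocycle rigidity for friendly pairs on quotients by irreducible lattices, cocompact or not. Their solutions are smooth vectors of $L^2(\cX)$. Such vectors can be unbounded in the cusps, so they cannot be fed into a KAM scheme. This is not an artifact of the method: a smoothed distance function on a noncompact $\cX$ is unbounded, although all its derivatives are bounded. Two questions arise.

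\smallskip
$(Q_1)$ Does local rigidity of parabolic actions persist on noncompact quotients, such as the space of unimodular lattices?

\smallskip
$(Q_2)$ Which property of $\Gamma$ is really needed?

\smallskip
We know of no earlier local rigidity theorem for a parabolic action on a noncompact quotient.

\subsection{Results of the paper}
In the next two theorems, $\fa$ is a geometrically stable abelian subalgebra that contains a full friendly pair. It may contain semisimple elements.

\begin{theorem}\label{th:main}
There is $\ell\in\mathbb N$ such that $\alpha_\fa$ is $C^{\infty,\ell,\infty}$ locally rigid on $\cX=\Gamma\backslash G$ for every discrete subgroup $\Gamma$ with $H^1(\cX,\RR)=0$. This includes every lattice, cocompact or not, irreducible or not. Both $\ell$ and the admissible size of the perturbation depend only on $\g$ and $\fa$.
\end{theorem}

Two strongly orthogonal root vectors of $\mathfrak{sl}(n,\RR)$ form a full friendly pair, so Theorem \ref{th:main} contains \cite[Theorem 1.2]{W}. It follows from a classification valid for all $\Gamma$.

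Write $\cX=\tGa\backslash\tG$ with $\tG$ simply connected. Let $\fz$ be the centralizer of $\fa$ in $\g$. Let $\tZ$ be the simply connected group with Lie algebra $\fz$; it maps to $\tG$. A homomorphism $\zeta:\tGa\to\tZ$ defines an action $\gamma\cdot y=\gamma y\zeta(\gamma)^{-1}$ of $\tGa$ on $\tG$, which preserves the vector fields in $\fa$. Denote the quotient by $\cX_\zeta$.

\begin{theorem}\label{th:class}
There are $\ell\in\mathbb N$ and $\eps_0>0$, depending only on $\g$ and $\fa$, with the following property. Let $\Gamma\subset G$ be any discrete subgroup and let $\tE$ be a perturbation with $\norm{\Psi-\iota}_{C^\ell}<\eps_0$. Then there are $T\in GL(\fa)$, a homomorphism $\zeta:\tGa\to\tZ$ whose action on $\tG$ is free and properly discontinuous, and a $C^\infty$ diffeomorphism $F:\cX_\zeta\to\cX$ with $F^*\tE=T$.
\end{theorem}

In the two corollaries, $\Gamma$ is any lattice or, more generally, any discrete subgroup with $H^1(\cX,\RR)=0$.

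\begin{corollary}\label{cor:horo}
Suppose $\fa$ is the nilradical of a parabolic subalgebra, is abelian, and contains, in each simple ideal, the root spaces of two strongly orthogonal restricted roots. Then $\alpha_\fa$ is $C^{\infty,\ell,\infty}$ locally rigid.

In particular this holds for the upper right $p\times q$ block of $\mathfrak{sl}(p+q,\RR)$, for all $p,q\geq2$, and for $\Gamma=SL(p+q,\ZZ)$.
\end{corollary}

The blocks with $|p-q|\le1$ are the subgroups in question $(Q_3)$ of \cite{W}. That question is settled there for cocompact lattices and $n\geq6$; Corollary \ref{cor:horo} covers all lattices and all $n\geq4$. Other examples occur in $Sp(2n,\RR)$ and $SU(n,n)$ for $n\geq2$, in $SO(p,q)$ for $p,q\geq2$ with $p+q\geq5$, and in products of these groups.

\begin{corollary}\label{cor:weak}
Let $n=p+q+1$ with $p,q\geq2$. Let $\fa_1$ be the $p\times q$ block of $\mathfrak{sl}(n-1,\RR)\subset\mathfrak{sl}(n,\RR)$, let $\bx=\diag(1,\dots,1,1-n)$, and put $\fa=\fa_1\oplus\RR\bx$. Then the weakly partially hyperbolic action $\alpha_\fa$ is $C^{\infty,\ell,\infty}$ locally rigid.
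\end{corollary}

The hypothesis on $\Gamma$ in Theorem \ref{th:main} cannot be dropped.

\begin{proposition}\label{po:sharp}
For $\fa\subset\mathfrak{sl}(5,\RR)$ as in Corollary \ref{cor:weak}, there is a discrete subgroup $\Gamma\cong\ZZ^2$ for which $\alpha_\fa$ is not locally rigid, for any $\ell$.
\end{proposition}

\begin{remark}
Like \cite{W}, we assume geometric stability. We do not know whether, without it, every small perturbation on an arbitrary quotient is conjugate to some algebraic action. Also, our hypothesis asks for a friendly pair in every simple factor. We therefore recover \cite[Theorem 1.1]{W} only in that case; its other cases rely on irreducibility of the lattice.
\end{remark}

\section{Proof strategy}

We use no invariant measure, spectral gap or unitary representation. All the analysis takes place on balls of $\tG$ of radius about $L=\log(1/\eps)$, where $\eps$ is the current error.

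\subsection{The linearized equation}
On such a ball we solve the almost cocycle equation in the class of functions of size $e^{o(L)}$, with error $e^{-cL}$ (Section \ref{sec:linear}). The starting point is an identity in the enveloping algebra of $\mathfrak{sl}(2,\RR)$. It recovers $X_1f$ from $uf$ at cost $S$ and with error $S^{-2}$. Since the gain exceeds the cost, the higher rank trick of \cite{KS1} applies and produces a cocycle over the hyperbolic pair $(X_1,X_2)$. We integrate that cocycle along stable and unstable directions, in the spirit of \cite{KS1,DK2}. Uniqueness comes from a quantitative form of Mautner's argument \cite{Mau}.

\subsection{Directional smoothing}
As in \cite{W}, we smooth along directions that commute with an element of $\fa$. These directions generate $\g$ but need not span it. We therefore measure regularity in the anisotropic scale they define, following \cite{RS}. In that scale the iteration has tame estimates (Section \ref{sec:smooth}).

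\subsection{The iteration}
The conjugacy is not expected to stay near the identity, so we do not iterate on diffeomorphisms of $\cX$. We iterate on \emph{atlases} of local almost conjugacies, whose transition maps are almost right translations by small elements of $\tZ$. Each step glues the charts into one chart of radius comparable to $L$, corrects it, and restricts it again (Section \ref{sec:step}). The limit is an exact geometric structure, and $\zeta$ is its holonomy (Section \ref{sec:conv}). Quotients of the form $\cX_\zeta$ appear in a different rigidity problem in \cite{Gh}.

\section{Notations and preparatory steps}

\subsection{Notation}
We lift $\Psi$ to $\tG$. Constants $C$ depend only on $\g$, $\fa$ and the indicated subscripts.

Equip $\tG$ and $\tZ$ with the left invariant metrics given by a multiple of the Cartan inner product. We take the multiple so large that $B(e,100)$ is a small convex exponential neighborhood. Put $|g|=\dist(e,g)$, so that $\norm{\Ad g}\leq e^{C|g|}$. For a nilpotent $E\in\g$ we have $|\exp sE|\leq C_E\log(2+|s|)$.

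We write $\pi(g)f(y)=f(yg)$, and $\pi(m)=\int\pi(g)\,dm(g)$ for a signed measure $m$. Vector fields are identified with $\g$-valued functions. For $E\in\fa$, the Lie derivative is $\cL_Ef=Ef+[E,f]$. For $f$ with values in $\g$ and $p$ with values in $\Hom(\fa,\g)$, put
\[
(\da f)_E=\cL_Ef,\qquad (\da p)_{E,E'}=\cL_Ep_{E'}-\cL_{E'}p_E .
\]
By \eqref{eq:stable} we can fix a subspace $\fT\subset\Hom(\fa,\fa)$ complementary to $B^1=B^1(\fa,\g)$ in $Z^1=Z^1(\fa,\g)$. Then
\begin{equation}\label{eq:slice}
Z^1=B^1\oplus\fT T^{-1}\qquad\text{for all $T\in GL(\fa)$ near $I$,}
\end{equation}
with uniformly bounded projections.

Let $\fz(E)$ be the centralizer of $E$. Call $H$ \emph{hyperbolic} if $\ad H$ is diagonalizable over $\RR$. We use two generation facts.
\begin{enumerate}
\item[(G1)] If $H$ is full and hyperbolic, its eigenvectors with nonzero eigenvalue generate $\g$. Indeed, they generate an ideal that meets every simple ideal.
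\item[(G2)] $\fz(v)$ and $\fs_2$ generate $\g$, because $\fz(v)$ contains all highest weight vectors of $\fs_2$. The same holds for $\fz(u)$ and $\fs_1$, and hence for $\fz(u)+\fz(v)$.
\end{enumerate}
Every nonzero element of $\fc=\RR X_1+\RR X_2$ is hyperbolic. It is also full, since $\fs_1\oplus\fs_2$ projects injectively to each simple ideal.

\subsection{The centralizer}
Let $\g=\bigoplus_\chi\g_\chi$ be the decomposition into Lyapunov subspaces of $\fa$. Thus the eigenvalues of $\ad E$ on $\g_\chi$ have real part $\chi(E)$. Each $\g_\chi$ is $\fz$-invariant.

\begin{lemma}\label{le:cent}
The Lie algebra $\fz$ is nilpotent. A product of $l\geq1$ elements of the unit ball of $\tZ$ acts on $\g_0$ with norm at most $Cl^{\dim\g}$.
\end{lemma}

\begin{proof}
The algebra $\fz$ contains the Jordan components of its elements. Let $\eta\in\fz$ be semisimple. For $l\in\fa^*$, the map $E\mapsto l(E)\eta$ is a cocycle. So \eqref{eq:stable} gives $\eta=E'+[E,\xi]$ with $E,E'\in\fa$ and $\xi\in\g$.

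Write $E'=E'_s+E'_n$. Both $[E,\xi]$ and $E'_n$ are Killing-orthogonal to $\fz$. Hence so is the semisimple element $\eta-E'_s\in\fz$. Pairing it with its own hyperbolic and elliptic parts shows that it vanishes.

Thus the semisimple part of any element of $\fz$ is the semisimple part of an element of $\fa$. It is therefore central in $\fz$, and has imaginary eigenvalues on $\g_0$. By Engel's theorem $\fz$ is nilpotent. By Lie's theorem $\tZ$ acts on $\g_0\otimes\CC$ by triangular matrices with diagonal entries of modulus one, which gives the bound.
\end{proof}

\subsection{Almost flat transition functions}

\begin{lemma}\label{le:fill}
Let $R\geq1$ and $\theta\le1$. Suppose elements $z_{ww'}\in\tZ$ with $|z_{ww'}|\leq\theta$ are given for $w,w'\in B(x,CR)$ with $\dist(w,w')\leq10$. Suppose that $\dist(z_{ww'}z_{w'w''},z_{ww''})\leq\delta$ whenever all three are defined.

Then there are $g_w\in\tZ$, for $w\in B(x,R)$, such that $g_x=e$, each $g_w$ is a product of at most $\dist(x,w)+1$ of the given elements, and
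\[
\dist(g_wg_{w'}^{-1},z_{ww'})\leq CR^2e^{C\theta R}\delta,
\]
provided the right side is less than $1$. The same holds with $\RR$ in place of $\tZ$, with no bound on $|z_{ww'}|$ and with no exponential factor.
\end{lemma}

\begin{proof}
We first show that a loop of length $l\geq1$ through $e$ bounds a $C$-Lipschitz map of a square of side $Cl$. Write $\tG=\exp(\mathfrak p)\widetilde K$. The left logarithmic derivative of $Y\mapsto\exp(tY)$ is $(1-e^{-t\ad Y})/\ad Y$. Since $\ad Y$ is symmetric, its value on a vector of $\mathfrak p$ has norm increasing in $t$. Moreover, the $\mathfrak k$-component of this value is no longer than its $\mathfrak p$-component. So the maps $\exp(Y)k\mapsto\exp(tY)k$, $0\leq t\leq1$, are uniformly Lipschitz. They push the loop into $\widetilde K$ along tracks of length at most $l$. The group $\widetilde K$ is the product of a Euclidean space and a compact simply connected group, where the claim is clear.

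Now let $g_w$ be the product of the $z$'s along a chain from $w$ to $x$ with steps at most $1$. Then $g_w^{-1}z_{ww'}g_{w'}$ is, up to $O(R)$ applications of the cocycle relation, the product around a loop of length $O(R)$. Fill this loop by a grid of $O(R^2)$ triangles of diameter at most $1$. The product becomes a product of $O(R^2)$ elements of size $O(\delta)$, each conjugated by a product of $O(R)$ of the $z$'s. Such a conjugation multiplies sizes by at most $e^{C\theta R}$.
\end{proof}

We fix a smooth function $\psi\geq0$ supported in $B(e,2)$ and equal to $1$ on $B(e,3/2)$. A \emph{net} is a maximal $1$-separated subset of $\tG$.

\section{Directional smoothing operators}\label{sec:smooth}

Let $\cV$ be a finite set that generates $\g$, and let $\fh$ be its span. Put $\fh_1=\fh$ and $\fh_{i+1}=\fh_i+[\fh,\fh_i]$. Choose a basis $(e_k)$ adapted to this filtration, with degrees $d_k\in[1,\nu]$. For $\lambda\geq1$ put $e_k^\lambda=\lambda^{-d_k}e_k$ and
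\[
\norm{f}_{r,\lambda}=\max_{0\le i\leq r}\ \max_{k_1,\dots,k_i}\ \sup|e^\lambda_{k_1}\cdots e^\lambda_{k_i}f| .
\]
This norm decreases as $\lambda$ increases, and $\norm{f}_{C^r}\leq C_r\lambda^{\nu r}\norm{f}_{r,\lambda}$.

The inequality $\sup|\xi f|^2\leq C\sup|f|\sup|\xi^2f|$ along flow lines gives the usual interpolation inequalities for these norms, uniformly in $\lambda$. They imply Moser's inequality: if $\Phi$ is smooth and the $f_i$ take values in a fixed compact set, then
\begin{equation}\label{eq:moser}
\norm{\Phi(f_1,\dots,f_m)}_{r,\lambda}\leq C_{r,\Phi}\Big(1+\sum_i\norm{f_i}_{r,\lambda}\Big).
\end{equation}
On balls, the left side is taken over a slightly smaller ball.

A \emph{kernel of order $N$} is a function $\varrho\in C_c^\infty(\RR)$ with $\int\varrho=1$ and $\int t^j\varrho=0$ for $0<j<N$. Such kernels exist with support in any given interval. For $V\in\g$ set
\[
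\Delta_Vf=f-\int\varrho(t)\,\pi(\exp(tV/\lambda))f\,dt .
\]
For kernels supported in a fixed compact set, Taylor's formula gives
\begin{equation}\label{eq:taylor}
|\Delta_Vf(y)|\leq C_N\lambda^{-k}\sup_{|t|\leq C/\lambda}|V^kf(y\exp tV)|,\qquad 0\leq k\leq N.
\end{equation}

\begin{lemma}\label{le:moll}
There are $V_1,\dots,V_m\in\cV$ and, for each $N$, kernels $\varrho_1,\dots,\varrho_m$ of order $N$ supported in a fixed compact set, such that
\[
P_\lambda=(1-\Delta_{V_1})\cdots(1-\Delta_{V_m})
\]
satisfies $\norm{P_\lambda f}_{r,\lambda}\leq C_{r,N}\sup|f|$ for all $r$ and all $\lambda\geq C$.
\end{lemma}

\begin{proof}
The structure constants of $\g$ in the basis $(e_k^\lambda)$ are polynomials in $1/\lambda$. At $1/\lambda=0$ they define a nilpotent Lie algebra generated by $\cV$. In exponential coordinates for this basis, the group law depends smoothly on $1/\lambda$ near $0$, on any given compact set. The same is then true of the map
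\[
(t_1,\dots,t_m)\mapsto\exp(t_1V_1/\lambda)\cdots\exp(t_mV_m/\lambda).
\]
By the Chow--Rashevskii theorem, for suitable $V_1,\dots,V_m$ the limit map is a submersion at some point $(t_i^*)$. Take $\varrho_i$ supported near $t_i^*$. Then $P_\lambda=\pi(m_\lambda)$, where $m_\lambda$ has a smooth density in these coordinates, with support and derivatives bounded uniformly in $\lambda$. Each derivative $e_k^\lambda$ of $P_\lambda f$ can be moved onto this density.
\end{proof}

The operator $P_\lambda$ only involves translations of size $C/\lambda$, and
\begin{equation}\label{eq:tele}
f-P_\lambda f=\sum_i(1-\Delta_{V_1})\cdots(1-\Delta_{V_{i-1}})\Delta_{V_i}f.
\end{equation}

\section{Almost cocycle equation}\label{sec:linear}

\subsection{Notations and main result}
In this section we consider families of smooth functions. Each member comes with a number $L$ and is defined on $B(cL)=B(e,cL)$. All estimates are uniform over the family and are asserted for large $L$. The letter $c$ denotes a positive constant that may depend on the family and may be decreased finitely many times. We say that $f$ is
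\begin{itemize}
\item \emph{subexponential} if $\sup|f|\leq e^{o(L)}$;
\item \emph{moderate} if $\norm{f}_{C^r}\leq e^{o(L)}$ for each fixed $r$;
\item \emph{H\"older} if it is subexponential and, for some fixed $\alpha>0$, we have $|f(yg)-f(y)|\leq e^{o(L)}|g|^\alpha+e^{-cL}$ for $|g|\leq1$;
\item \emph{negligible} if $\sup|f|\leq e^{-cL}$.
\end{itemize}
We write $f\approx f'$ if $f-f'$ is negligible. We write $f\sim f'$ if $f-f'$ is the sum of a constant and a negligible function; the constant may depend on the member of the family. Below, $\eta>0$ is a small fixed number, chosen anew in each argument so that all points considered lie in the domain.

\begin{proposition}\label{po:lin}
\begin{enumerate}
\item If $f$ is moderate and $\g$-valued, and $\cL_uf\sim0$ or $\cL_vf\sim0$, then $f\sim0$.
\item If $p$ is moderate and $\Hom(\fa,\g)$-valued, and $\da p\approx0$, then $p\sim\da h$ for some moderate $h$.
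\end{enumerate}
\end{proposition}

Call a choice of $\lambda$ and $N$ in Section \ref{sec:smooth} \emph{admissible} if $N\to\infty$, $\lambda\to\infty$, $\lambda\le e^{o(L)}$, $\lambda^{-N}\leq e^{-2L}$, and the constants $C_N$ and $C_{r,N}$ are $e^{o(L)}$ for each fixed $r$. In that case $P_\lambda$ maps subexponential functions to moderate ones. We shall use four elementary facts.

\smallskip
(F1) \emph{If $f$ is moderate and negligible, so are its derivatives.} This is interpolation on unit balls.

\smallskip
(F2) \emph{Let $D_i$ be fixed left invariant differential operators. Suppose $\sum D_if_i\approx q$ and $f_i\approx f_i'$, where $q$ and the $f_i'$ are moderate. Then $\sum D_if_i'\approx q$.} To see this, convolve with a bump function of width $e^{-\eta L}$. This changes moderate functions negligibly. After integration by parts, it turns $D_i(f_i-f_i')$ into a negligible function.

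\smallskip
(F3) \emph{Given finitely many moderate functions $q$, there is an admissible choice with $|\Delta_Vq|\leq e^{-2L}$ for all $V\in\cV$.} Take $\lambda=e^{4L/N}$, let $N\to\infty$ slowly, and use \eqref{eq:taylor}.

\smallskip
(F4) \emph{For an admissible choice and a subexponential $f$, $\Delta_Vf\sim0$ implies $\Delta_Vf\approx0$.} Average $\Delta_Vf$ along the flow of $V$ against a fixed bump function $\beta$ of integral one. The result is the integral of $f$ along that flow against $\beta-\beta*(\lambda\varrho(\lambda\,\cdot))$, whose $L^1$ norm is at most $C_N\lambda^{-N}$.

\smallskip
For $H\in\g$ and $r\geq0$, the truncated resolvent $J_H=-\int_0^re^{-t}\pi(\exp tH)\,dt$ satisfies
\begin{equation}\label{eq:res}
J_H(H-1)=(H-1)J_H=1-e^{-r}\pi(\exp rH).
\end{equation}

\subsection{Almost invariant functions}

\begin{lemma}\label{le:hyp}
Let $H$ be a fixed full hyperbolic element, and let $r\geq1$ and $0<\alpha\le1$. Suppose that on $B(R+Cr)$, for some constant $a$,
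\[
|f(y\exp tH)-f(y)-at|\leq\delta\quad(|t|\leq1),\qquad
|f(yg)-f(y)|\leq M|g|^\alpha+\delta\quad(|g|\leq1).
\]
Then $|f(yg)-f(y)|\leq C(r\delta+Me^{-\alpha r/C})$ for $y\in B(R)$ and $|g|\leq1$.
\end{lemma}

\begin{proof}
By (G1), $g$ is a product of boundedly many elements $\exp\xi$ with $|\xi|\leq1$, $[H,\xi]=j\xi$ and $j\neq0$. So assume $g=\exp\xi$, and choose $t=\pm r$ with $jt>0$. Then $g\exp(tH)=\exp(tH)\exp(e^{-jt}\xi)$. Evaluate $f$ at $y$ times each side. The two terms $at$ cancel, and the estimate follows.
\end{proof}

\begin{lemma}\label{le:liou}
Let $E$ be a fixed full element that is hyperbolic or nilpotent. If $f$ is H\"older and $Ef\sim0$, then $f\sim0$.
\end{lemma}

\begin{proof}
If $E$ is hyperbolic, Lemma \ref{le:hyp} with $r=\eta L$ shows that $\pi(g)f\approx f$, uniformly for $|g|\leq1$. Summing $O(L)$ such differences gives $f\sim0$.

Let $E$ be nilpotent and complete it to a triple $(E,H,\bar E)$. Put $n(s)=\exp sE$, $\bar n(t)=\exp t\bar E$ and $S=e^{\eta L}$. If $Ef\approx a$, then $f(n(S))-f(e)\approx aS$, so $a$ is negligible. Hence $\pi(n(s))f\approx f$ for $|s|\leq 3S$. For $1+St=e^\tau$ we have
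\[
\exp(\tau H)=\bar n(-te^{-\tau})\,n(S)\,\bar n(t)\,n(-Se^{-\tau}).
\]
This is a matrix identity in $SL(2,\RR)$, and it lifts to $\tG$ by continuity. If $|\tau|\leq1$ then $|t|\leq2/S$, so the factors $\bar n$ change $f$ negligibly. Thus $\pi(\exp\tau H)f\approx f$ for $|\tau|\leq1$. Since $H$ is full, Lemma \ref{le:hyp} applies as before.
\end{proof}

\subsection{An approximate inverse}

\begin{lemma}\label{le:param}
Let $(u,X,\bar u)$ be a triple spanning $\fs$. For $S\geq1$,
\[
X=K_S\,u+R_S,
\]
where $K_S$ and $R_S$ are sums of boundedly many operators $\pi(m)D$. Here $D$ lies in a fixed finite subset of the enveloping algebra of $\fs$. The measure $m$ is supported on the elements of size at most $C\log(2S)$ in the subgroup with Lie algebra $\fs$. Its total mass is at most $CS$ for $K_S$, and at most $CS^{-2}$ for $R_S$.
\end{lemma}

\begin{proof}
Put $D_0=2X(X-1)$. The commutation relations give $u^2\bar u^2=D_0+D_1u$ and $uD_0=D_2u$, with $D_1,D_2$ in the enveloping algebra.

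Fix $\beta\in C_c^\infty(0,1)$ with integral one, and put $M_\beta=\int\beta(s)\pi(\exp(Ssu))\,ds$. Integration by parts gives $M_\beta u^2=S^{-2}M_{\beta''}$. Also $1-M_\beta=I_Su$, where
\[
I_S=-\int\beta(s)\int_0^{Ss}\pi(\exp tu)\,dt\,ds
\]
has mass at most $CS$. Therefore
\[
D_0=M_\beta D_0+I_SuD_0=S^{-2}M_{\beta''}\bar u^2+(I_SD_2-M_\beta D_1)u .
\]
Finally, \eqref{eq:res} with $r=2\log S$ gives $X=\frac12J_XD_0+S^{-2}\pi(\exp rX)X$.
\end{proof}

\subsection{Higher rank trick}

\begin{lemma}\label{le:trick}
Let $p_u,p_v$ be moderate scalar functions with $vp_u\sim up_v$. Then there are moderate $\phi_1,\phi_2$ with
\[
v\phi_1\approx X_1p_v,\qquad u\phi_2\approx X_2p_u,\qquad X_2\phi_1\approx X_1\phi_2 .
\]
\end{lemma}

\begin{proof}
Put $\mathfrak w=vp_u-up_v$. Its average over $\{\exp(su+tv):0\leq s,t\leq e^{\eta L}\}$ is negligible, by Stokes' formula. Hence $\mathfrak w\approx0$.

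Let $K^i_S,R^i_S$ be given by Lemma \ref{le:param} for $\fs_i$. The operators for $\fs_1$ commute with $\fs_2$ and with the operators for $\fs_2$, and vice versa. Put $\phi_1^S=K_S^1p_u$ and $\phi_2^S=K^2_Sp_v$. Then
\begin{equation}\label{eq:trick}
X_2\phi_1^S-X_1\phi_2^{S'}=K^1_SK^2_{S'}\mathfrak w+R^2_{S'}K^1_Sp_u-R^1_SK^2_{S'}p_v .
\end{equation}
Choose $S_*=e^{\eta L}$ so that $\norm{\mathfrak w}_{C^k}\le S_*^{-3}$, where $k$ bounds the order of the derivatives that occur. For $S,S'\in[1,S_*]$ within a factor $2$ of each other, \eqref{eq:trick} is at most $e^{o(L)}/S$. Summing over dyadic scales,
\[
|X_2(\phi_1^{S_*}-\phi_1^S)|\leq e^{o(L)}/S\qquad(1\leq S\leq S_*).
\]
The first derivatives of $\phi_1^S$ are at most $S^Ce^{o(L)}$. Apply Lemma \ref{le:hyp} to $\phi_1^{S_*}-\phi_1^S$, with $H=X_2$, $\alpha=1$ and $r$ a large multiple of $\log S_*$. For $\phi=\phi_1^{S_*}-\phi_1^{S_*}(e)$ this gives
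\[
|\phi(yg)-\phi(y)|\leq e^{o(L)}\big(S^C|g|+S^{-1}\big)\qquad(|g|\leq1,\ 1\leq S\leq S_*).
\]
Optimizing in $S$ shows that $\phi$ is H\"older. Moreover,
\[
v\phi=X_1p_v-R^1_{S_*}p_v+K^1_{S_*}\mathfrak w\approx X_1p_v .
\]

Let $\cV$ consist of a basis of $\fz(v)$ and a basis of $\fs_2$; it generates $\g$ by (G2). Apply (F3) to $X_1p_v$ and to the derivatives of $p_u$ that occur in $K^1_{S_*}p_u$. If $V\in\fs_2$, then $\Delta_V$ commutes with $K^1_{S_*}$, so $\Delta_V\phi\approx0$. If $V\in\fz(v)$, then $\Delta_V\phi$ is H\"older and
\[
v\Delta_V\phi=\Delta_Vv\phi\approx\Delta_VX_1p_v\approx0 .
\]
So $\Delta_V\phi\approx0$ by Lemma \ref{le:liou} and (F4). By \eqref{eq:tele}, $\phi$ differs negligibly from the moderate function $\phi_1=P_\lambda\phi$.

Construct $\phi_2$ symmetrically. The three relations hold before smoothing, the last one by \eqref{eq:trick} with $S=S'=S_*$. By (F2) they hold for $\phi_1$ and $\phi_2$.
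\end{proof}

\begin{lemma}\label{le:cartan}
If $\phi_1,\phi_2$ are moderate and $X_2\phi_1\approx X_1\phi_2$, there is a moderate $h$ with $X_ih\sim\phi_i$ for $i=1,2$.
\end{lemma}

\begin{proof}
Define $\phi_H$ for $H\in\fc$ by linearity, so that $H'\phi_H\approx H\phi_{H'}$. Let $\g=\bigoplus\g^j$ be the weight decomposition for $\fc$. We construct a $1$-form $\omega$ that plays the role of $dh$, defining it on a basis of weight vectors. Resolvents are truncated at $r=\eta L$.

\emph{Nonzero weights.} Let $\xi\in\g^j$ with $j\neq0$. For $H\in\fc$ with $j(H)=1$, consider the subexponential function $J_H\xi\phi_H$. If also $j(H')=1$, then $(H'-1)\xi=\xi H'$. So \eqref{eq:res} gives
\[
J_H\xi\phi_H\approx J_HJ_{H'}\xi H'\phi_H\approx J_HJ_{H'}\xi H\phi_{H'}\approx J_{H'}\xi\phi_{H'}.
\]
Let $\cV$ be a basis of weight vectors for $\bigoplus_{k\notin\RR j}\g^k$. It generates $\g$, by (G1) applied to a nonzero element of $\ker j$. For $V\in\cV$ of weight $k$, choose $H$ with $j(H)=1$ and $k(H)=0$. Then $\Delta_V$ commutes with $J_H$, so $\Delta_VJ_H\xi\phi_H\approx0$ for a choice as in (F3). By \eqref{eq:tele} there is a moderate function $\omega(\xi)\approx J_H\xi\phi_H$. By \eqref{eq:res}, (F2) and linearity in $H$,
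\begin{equation}\label{eq:omega}
(H-j(H))\,\omega(\xi)\approx\xi\phi_H\qquad\text{for all }H\in\fc .
\end{equation}

\emph{Zero weight.} By (G1), $\g^0$ has a basis of brackets $[\xi,\xi']$ with $\xi\in\g^j$, $\xi'\in\g^{-j}$ and $j\neq0$. On this basis put $\omega([\xi,\xi'])=\xi\omega(\xi')-\xi'\omega(\xi)$. Then \eqref{eq:omega} gives
\[
H\omega([\xi,\xi'])\approx\xi\xi'\phi_H-\xi'\xi\phi_H=[\xi,\xi']\phi_H .
\]
So \eqref{eq:omega} also holds for $j=0$. In terms of Lie derivatives, $\cL_H\omega\approx d\phi_H$.

\emph{Closedness.} It follows that $\cL_Hd\omega\approx0$. Thus, if $\xi$ and $\xi'$ have weights with sum $j$, the function $\Omega=d\omega(\xi,\xi')$ satisfies $(H-j(H))\Omega\approx0$. If $j\neq0$, then $\Omega\approx0$ by \eqref{eq:res}. If $j=0$, then $\Omega\sim0$ by Lemma \ref{le:liou}.

So $d\omega\approx\Omega_0$, where $\Omega_0$ is a left invariant $2$-form of weight zero with $d\Omega_0\approx0$. Since $H^2(\g,\RR)=0$, we have $\Omega_0\approx d\omega_0$ with $\omega_0$ left invariant, subexponential and of weight zero. Subtracting $\omega_0$ does not change $\cL_H\omega$. We may therefore assume $d\omega\approx0$.

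\emph{Integration.} Let $z_{ww'}$ be the integral of $\omega$ along the geodesic from $w'$ to $w$. By Stokes' formula, these numbers satisfy the cocycle relation up to a negligible error. Lemma \ref{le:fill} gives subexponential $g_w\in\RR$ with $g_w-g_{w'}\approx z_{ww'}$. The functions $g_w+\int_w^y\omega$ on $B(w,3)$ agree up to negligible errors on overlaps, and their differentials are $\approx\omega$. Patch them with the partition of unity defined by $\psi$ and a net. This gives a moderate $h$ with $dh\approx\omega$. Then $d(Hh-\phi_H)\approx0$, so $Hh\sim\phi_H$.
\end{proof}

\subsection{Proof of Proposition \ref{po:lin}}
Choose a complete flag $\g=W_0\supset W_1\supset\cdots$ such that $\ad u$ and $\ad v$ map $W_i$ into $W_{i+1}$.

(1) Suppose $f\sim0$ modulo $W_i$. Then $[u,f]\sim0$ modulo $W_{i+1}$, and hence $uf\sim0$ modulo $W_{i+1}$. Lemma \ref{le:liou} gives $f\sim0$ modulo $W_{i+1}$. We conclude by induction. The proof for $v$ is the same.

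(2) First let $p_u,p_v$ be scalar with $vp_u\sim up_v$. Take $\phi_1,\phi_2$ and $h$ from Lemmas \ref{le:trick} and \ref{le:cartan}. Then
\[
X_1(vh-p_v)\approx v\phi_1-X_1p_v\approx0,\qquad X_2(uh-p_u)\approx u\phi_2-X_2p_u\approx0 .
\]
By Lemma \ref{le:liou}, $uh\sim p_u$ and $vh\sim p_v$.

Now let $p$ be as in the statement. Suppose that, after subtracting a coboundary, $p_u\sim q_u$ and $p_v\sim q_v$ with $q_u,q_v$ moderate and $W_i$-valued. Then $\cL_vq_u\sim\cL_uq_v$. The projections of $q_u,q_v$ to $W_i/W_{i+1}$ therefore satisfy the scalar hypothesis. Subtracting another coboundary replaces $W_i$ by $W_{i+1}$. After finitely many steps we reach $p_u\sim0$. For any $E\in\fa$ we then have $\cL_up_E\approx\cL_Ep_u\sim0$, so $p_E\sim0$ by (1).\qed

\section{The iterative step}\label{sec:step}

From now on $\fh=\fz(u)+\fz(v)$. The subspaces $\fz(u)$ and $\fz(v)$ are $\tZ$-invariant, so each is the sum of its intersections with the $\g_\chi$. We can thus choose a spanning set $\cV$ of $\fh$, each element of which lies in $\fz(u)$ or $\fz(v)$, and in a single $\g_\chi$. The group $\tZ$ preserves the filtration $(\fh_i)$. So right translation by a bounded element of $\tZ$ changes $\norm{\cdot}_{r,\lambda}$ by a factor at most $C_r$.

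\begin{definition}
An \emph{$(\eps,\theta,b,N)$-atlas} for $\tE$ consists of
\begin{itemize}
\item smooth maps $F_x(y)=y\exp f_x(y)$ on $B(x,3)$, for all $x\in\tG$;
\item elements $T_x\in I+\fT$, for all $x\in\tG$;
\item elements $z_{xx'}\in\tZ$, for $\dist(x,x')\leq10$.
\end{itemize}
These data are required to be invariant under left translation by $\tGa$, and to satisfy the following conditions.
\begin{enumerate}
\item[(A1)] $\norm{f_x}_{C^1}$, $|T_x-I|$ and $|z_{xx'}|$ are at most $\theta$.
\item[(A2)] Wherever they are defined, and for $\dist(x,x')\le10$, the quantities
\begin{gather*}
|F_x^*\tE-T_x|,\qquad |T_x-T_{x'}|,\\
\dist\big(F_x(y),F_{x'}(yz_{xx'})\big),\qquad\dist(z_{xx'}z_{x'x''},z_{xx''})
\end{gather*}
are at most $\eps$.
\item[(A3)] $\norm{f}_{N,b}\leq1$, where $\norm{f}_{r,b}=\sup_x\norm{f_x}_{r,b}$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{po:step}
Let $n$ be a sufficiently large integer and put $\sigma=1/n$. For every $\mu\in(0,\sigma]$ there are $N=N(\mu)\geq1/\mu$ and $\eps(\mu)>0$, independent of $\Gamma$ and $\tE$, with the following property. Let
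\[
\eps\leq\eps(\mu),\qquad\theta\leq\sigma,\qquad b=\eps^{-\mu},\qquad\lambda=b^{1+\sigma},\qquad\norm{\Psi}_{C^N}\leq b.
\]
Then for every $(\eps,\theta,b,N)$-atlas there is an $(\eps^{1+3\sigma},\theta+\eps^{1/2},\lambda,N)$-atlas, denoted with primes, such that:
\begin{enumerate}
\item $\norm{f_x'-f_x}_{C^1}$, $|T_x'-T_x|$ and $\dist(z'_{xx'},z_{xx'})$ are at most $\eps^{1/2}$;
\item $\norm{f'}_{r,\lambda}\leq C_{r,N}(1+\norm{f}_{r,\lambda})$ for every $r$.
\end{enumerate}
\end{proposition}

\begin{proof}
The constants in (2) are those produced in Step 5; they depend only on $r,N,\g,\fa$.

Suppose the statement fails for infinitely many $n$. For each such $n$ choose a bad $\mu$ and put $N=\lceil3n^2/\mu\rceil$. There are then counterexamples with arbitrarily small $\eps$. Choose one for which $L=\log(1/\eps)\geq n$, and for which $L^n$ and all constants below that depend only on $N$ (or on $N$ and some $r\leq N$) are at most $b^{\sigma/10}$.

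We use the language of Section \ref{sec:linear} for the family indexed by $n$ and by the centers $x$. In this family
\begin{equation}\label{eq:params}
\sigma\to0,\qquad b\le\lambda\leq e^{o(L)},\qquad b^{-\sigma(N-1)/2}\leq e^{-nL},
\end{equation}
and the choice $(\lambda,N)$ is admissible. Write $O_*(\eps)$ for a quantity bounded by $\eps e^{o(L)}$, and $o_*(\eps)$ for $\eps$ times a negligible quantity. We shall construct a new atlas whose errors in (A2) are $o_*(\eps)$, and whose changes in (1) are $O_*(\eps)$. Since $\sigma\to0$, this is a contradiction for large $n$.

Constructions are made for one center, or one pair of centers, in each $\tGa$-orbit, and are transported by $\tGa$. In Steps 1--3 we fix $x$, and $B(R)$ means $B(x,R)$.

\smallskip
\noindent\emph{Step 1: a long chart.}
Lemma \ref{le:fill} gives $g_w$, for $w\in B(10L)$, with $g_x=e$ and $\dist(g_wg_{w'}^{-1},z_{ww'})=O_*(\eps)$. For $w,w'\in B(3L)$ it follows that
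\begin{equation}\label{eq:slow}
|g_wg_{w'}^{-1}|\leq2\sigma(\dist(w,w')+1),\qquad\norm{\Ad g_w^{\pm1}}\leq e^{C\sigma(\dist(x,w)+1)}\le e^{o(L)}.
\end{equation}

Let $y\in B(L)$. Say that $w\in B(3L)$ is \emph{active} at $y$ if $\dist(yg_w^{-1},w)\leq5/2$. By \eqref{eq:slow}, an active $w$ satisfies $\dist(x,w)\leq2\dist(x,y)+3$, and two active points $w,w'$ satisfy $\dist(w,w')\leq6$. By (A2), the points $F_w(yg_w^{-1})$ and $F_{w'}(yg_{w'}^{-1})$ are then $O_*(\eps)$ apart.

Active points exist. Put $w_0=y$ and $w_{k+1}=yg_{w_k}^{-1}$. By \eqref{eq:slow} this sequence stays in $B(2L)$, and
\[
\dist(w_{k+1},w_k)\leq2\sigma(\dist(w_k,w_{k-1})+1).
\]
So eventually $\dist(w_{k+1},w_k)\leq4\sigma$. Fix a net. A net point $w$ nearest to such a $w_k$ satisfies $\dist(yg_w^{-1},w)<3/2$.

Define $F(y)$ as the barycenter of these nearby points, by the equation
\[
\sum_{w\in\mathrm{net}}\psi(w^{-1}yg_w^{-1})\,\log\big(F(y)^{-1}F_w(yg_w^{-1})\big)=0 .
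\]
For every active $w$, in the net or not,
\begin{equation}\label{eq:long}
\dist\big(F(y),F_w(yg_w^{-1})\big)=O_*(\eps).
\end{equation}

For $w\in B(L/2)$ write $F(yg_w)=y\exp f^w(y)$ on $B(w,5/2)$. Locally, $f^w$ is a fixed smooth function of boundedly many of the functions $\psi(w'^{-1}\,\cdot)$ and $f_{w'}$, each translated on the right by $g_wg_{w'}^{-1}$, and of these elements themselves. The elements $g_wg_{w'}^{-1}$ that occur have size $O(\sigma)$. So \eqref{eq:moser} gives
\begin{equation}\label{eq:fw}
\norm{f^w}_{r,b'}\leq C_r(1+\norm{f}_{r,b'})\qquad\text{for all $r$ and all $b'\geq1$.}
\end{equation}
In particular $\norm{f^w}_{N,b}\leq C_N$. Interpolate this with \eqref{eq:long}. Since $N\to\infty$, we get $\norm{f^w-f_w}_{C^r}=O_*(\eps)$ for each fixed $r$. For $w=x$, the same reasoning gives \eqref{eq:fw} on $B(5)$ and the last estimate on all of $B(3)$.

Put
\[
p=\eps^{-1}\big(F^*\tE\circ T_x^{-1}-\iota\big),
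\]
and let $p^w$ be defined in the same way from the map $y\mapsto F(yg_w)$. Since $\tZ$ centralizes $\fa$,
\begin{equation}\label{eq:pw}
p(y)=\Ad(g_w^{-1})\,p^w(yg_w^{-1}).
\end{equation}
By \eqref{eq:moser} we have $\norm{p^w}_{N-1,b}\leq C_N\eps^{-1}b^{\nu+1}$. Also $|T_w-T_x|=O(L\eps)$, so $p^w$ is subexponential by (A2). By interpolation $p^w$ is moderate. By \eqref{eq:slow} and \eqref{eq:pw}, $p$ is moderate on $B(L/5)$.

The flow of $V$ through $y$ corresponds under \eqref{eq:pw} to the flow of $\Ad(g_w)V$. Hence \eqref{eq:taylor} with $k=N-1$, together with \eqref{eq:params}, gives the following. If $y\in B(L/5)$, $\dist(yg_w^{-1},w)\leq2$ and $V\in\fh$, then
\begin{equation}\label{eq:tiny}
|\Ad(g_w)V|\leq b^{\sigma/2}\quad\Longrightarrow\quad|\Delta_Vp(y)|\leq e^{-nL/2}.
\end{equation}

\smallskip
\noindent\emph{Step 2: the correction.}
The vector fields $E+\eps p_E$ commute. So $\da p$ is $\eps$ times a moderate function, and is negligible. By Proposition \ref{po:lin}, $p\approx\da h+q_0$ with $h$ moderate and $q_0$ constant. Then $\da q_0\approx0$. By \eqref{eq:slice}, after adding a constant to $h$, we may take $q_0=\tau T_x^{-1}$ with $\tau\in\fT$ subexponential.

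Put $T_x'=T_x+\eps\tau$ and $\widehat F^x(y)=F(y\exp\eps h(y))$. For moderate $k$, pullback by $y\mapsto y\exp\eps k(y)$ changes a moderate vector field $W$ by $\eps[k,W]$, up to $\eps^2$ times a moderate function. Therefore
\begin{equation}\label{eq:improved}
(\widehat F^x)^*\tE=T_x'+o_*(\eps)\qquad\text{on }B(cL).
\end{equation}

\smallskip
\noindent\emph{Step 3: smoothing the correction.}
We claim that $\Delta_Vh$ is negligible on $B(5)$ for each $V\in\cV$.

Suppose first that $V\in\g_0$, and say $V\in\fz(u)$. By Lemma \ref{le:cent}, $|\Ad(g_w)V|\leq CL^{\dim\g}\leq b^{\sigma/2}$ for all $w$. So \eqref{eq:tiny} holds on all of $B(L/5)$. As $\Delta_V$ commutes with $\cL_u$ and kills constants,
\[
\cL_u\Delta_Vh\approx\Delta_Vp_u\approx0 .
\]
Proposition \ref{po:lin}(1) and (F4) give $\Delta_Vh\approx0$. The case $V\in\fz(v)$ is the same.

Suppose next that $V\in\g_\chi$ with $\chi\neq0$. Choose $E\in\fa$ with $\chi(E)=2$. Put $a_t=\exp tE$ and $V_t=\Ad(a_{-t})V$. Then $V_t\in\fh$, and $|V_t|\leq Ce^{-t}$ for $t\ge0$. Integrate $\cL_Eh\approx p_E-q_0(E)$ along the flow of $E$ up to time $r=\eta L$, and apply $\Delta_V$. For small $\eta$ and $y\in B(5)$ this gives
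\[
\Delta_Vh(y)\approx\Ad(a_r)(\Delta_{V_r}h)(ya_r)-\int_0^r\Ad(a_t)(\Delta_{V_t}p_E)(ya_t)\,dt .
\]
By \eqref{eq:taylor}, the first term is at most $e^{Cr-kr+o(L)}$ for each fixed $k$, so it is negligible. For $w$ active at $ya_t$ we have $\dist(x,w)\leq C(1+t)$. So \eqref{eq:slow} gives $|\Ad(g_w)V_t|\leq Ce^{C\sigma t-t}\leq b^{\sigma/2}$. By \eqref{eq:tiny} the integral is negligible. This proves the claim.

By \eqref{eq:tele}, $h'=P_\lambda h$ differs negligibly from $h$ on $B(4)$. Both functions are moderate, so the same holds for their derivatives on $B(3)$. Define
\[
F_x'(y)=F(y\exp\eps h'(y)),\qquad y\in B(3).
\]
It is within $o_*(\eps)$ of $\widehat F^x$ in $C^1$. Hence $F_x'^*\tE=T_x'+o_*(\eps)$ and $\norm{f'_x-f_x}_{C^1}=O_*(\eps)$.

\smallskip
\noindent\emph{Step 4: the new transition functions.}
Let $\dist(x,x')\leq10$, and let $g_w$ and $g_w'$ be the elements of Step 1 for the centers $x$ and $x'$. The element $(g_w')^{-1}g_wz_{xx'}$ has size $O_*(\eps)$ at $w=x'$. It changes by $O_*(\eps)$ when $w$ moves by a unit step. So it has size $O_*(\eps)$ throughout $B(x,L)$. By \eqref{eq:long}, the points $\widehat F^{x'}(yz_{xx'})$ and $\widehat F^x(y)$ are $O_*(\eps)$ apart for $y\in B(x,cL)$.

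Near each point, $\widehat F^x$ is a right translation by some $g_w^{-1}$ followed by a map that is $C^1$-close to the identity and has moderate derivatives. We can therefore write
\[
\widehat F^{x'}(yz_{xx'})=\widehat F^x(y\exp\eps k(y)),
\]
where $k$ is subexponential and $\eps k$ is moderate. By interpolation, $k$ is moderate. Pull back $\tE$ by both sides and use \eqref{eq:improved}. This gives
\[
\da k\approx-\eps^{-1}(T'_{x'}-T'_x)(T_x')^{-1}.
\]
The right side is a constant in $\fT(T_x')^{-1}$. By Proposition \ref{po:lin}(1), $k\approx\xi$ for a constant $\xi$, and then $\da k\approx\da\xi\in B^1$. By \eqref{eq:slice}, both sides are negligible. Thus $T'_{x'}-T'_x=o_*(\eps)$, and $k\approx\xi_0$ for some $\xi_0\in\fz$.

Put $z'_{xx'}=\exp(-\eps\xi_0)z_{xx'}$. Then
\begin{equation}\label{eq:newtrans}
\dist\big(\widehat F^x(y),\widehat F^{x'}(yz'_{xx'})\big)=o_*(\eps)\qquad\text{on }B(x,cL).
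\end{equation}
This gives the third condition in (A2). For the fourth, \eqref{eq:newtrans} shows that $\widehat F^{x''}$ maps both $xz'_{xx'}z'_{x'x''}$ and $xz'_{xx''}$ to within $o_*(\eps)$ of $\widehat F^x(x)$. Both points lie in $B(x,1)$, where $\widehat F^{x''}$ is uniformly bi-Lipschitz. So they are $o_*(\eps)$ apart. We have now proved (A2) and (1), and (A1) follows from (1).

\smallskip
\noindent\emph{Step 5: high norms.}
By Lemma \ref{le:moll}, $\norm{\eps h'}_{r,\lambda}\leq C_{r,N}\eps^{3/4}$ on $B(x,4)$, for all $r$. Let $\Theta(y)=y\exp\eps h'(y)$. Then
\[
f_x'=\log\big(\exp(\eps h')\exp(f^x\circ\Theta)\big).
\]
For any function $\phi$, the chain rule gives
\[
e_k^\lambda(\phi\circ\Theta)=(e_k^\lambda\phi)\circ\Theta+\sum_la_{kl}\,(e_l^\lambda\phi)\circ\Theta,
\]
where $\norm{a_{kl}}_{r,\lambda}\leq C_{r,N}\eps^{3/4}\lambda^{2\nu}\leq C_{r,N}\eps^{1/2}$. Hence $\norm{f^x\circ\Theta}_{r,\lambda}\leq C_{r,N}\norm{f^x}_{r,\lambda}$. Now (2) follows from \eqref{eq:moser} and \eqref{eq:fw}.

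Finally, $\norm{f^x}_{N,b}\leq C_N$. So the $e^\lambda_k$-derivatives of $f^x$ of orders $1,\dots,N$ are at most $C_Nb^{-\sigma}$. By the same formulas, so are those of $f_x'$, with a larger $C_N$. Since $C_Nb^{-\sigma}\leq1$, this proves (A3) for the new atlas.
\end{proof}

\section{Proof of Theorem \ref{th:main} and Theorem \ref{th:class}}\label{sec:conv}

\subsection{Setting up the iterative process}
Fix a small $\sigma$ for which Proposition \ref{po:step} holds, and put $\ell=N(\sigma)$. Let $\eps_j=\eps_0^{(1+3\sigma)^j}$. Choose $\eps_0\leq\eps(\sigma)$ so small that $\sum_j\eps_j^{1/2}\leq\sigma$, and that $\norm{\Psi-\iota}_{C^\ell}<\eps_0$ implies $\norm{\Psi}_{C^\ell}\leq\eps_0^{-\sigma}$.

The data $F_x=\mathrm{id}$, $T_x=I$, $z_{xx'}=e$ form an $(\eps_0,0,\eps_0^{-\sigma},\ell)$-atlas. We apply Proposition \ref{po:step} repeatedly, starting with $\mu=\sigma$. The parameter $\theta$ stays below $\sigma$. Since $\eps_j^{-\mu(1+\sigma)}\leq\eps_{j+1}^{-\mu}$, the iteration can always be continued with the same $\mu$. Denote the functions of the $j$th atlas by $f^{(j)}$. By (2), all their $C^r$ norms are finite, uniformly in $x$.

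\subsection{Convergence}
We show that $\mu$ can eventually be replaced by $\mu'=\mu(1+2\sigma)/(1+3\sigma)$. Put $b_j=\eps_j^{-\mu}$ and $r=N(\mu')$. While $\mu$ is kept fixed, (2) shows that
\[
M_j=\norm{f^{(j+1)}}_{r,\,b_j^{1+\sigma}}
\]
satisfies $M_j\leq C_{r,N}(1+M_{j-1})$. So $M_j$ grows at most exponentially in $j$, and $M_j\leq b_j^\sigma$ for large $j$. For such $j$, $\norm{f^{(j+1)}}_{r,b'}\leq1$ with $b'=b_j^{1+2\sigma}=\eps_{j+1}^{-\mu'}$. For large $j$ we also have $\eps_{j+1}\leq\eps(\mu')$ and $\norm{\Psi}_{C^r}\leq b'$. We then continue the iteration with $\mu'$.

Repeating this, we arrange that the parameter $\mu_j$ used at step $j$ tends to $0$. Fix $r$. For large $j$ we have $N(\mu_j)\geq2r$. Then (A3) gives $\norm{f^{(j+1)}-f^{(j)}}_{C^{2r}}\leq C_r\eps_j^{-4r\nu\mu_j}$. Interpolating with (1),
\[
\norm{f^{(j+1)}-f^{(j)}}_{C^r}\leq C_r\,\eps_j^{1/4-2r\nu\mu_j},
\]
which is summable. So the atlases converge in $C^\infty$. The limit satisfies (A1) with $\theta=\sigma$, and (A2) with $\eps=0$. In particular, $T_x=T$ does not depend on $x$.

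\subsection{Proof of Theorem \ref{th:class}}
Apply Lemma \ref{le:fill} to the limit atlas, with $\delta=0$ and $R\to\infty$. This gives $g_w\in\tZ$, for all $w\in\tG$, with $z_{ww'}=g_wg_{w'}^{-1}$. As in Step 1, every $y\in\tG$ has an active point $w$ with $\dist(yg_w^{-1},w)<3/2$. The formula
\[
F(y)=F_w(yg_w^{-1})
\]
does not depend on the choice of the active point. It defines a smooth local diffeomorphism of $\tG$ with $F^*\tE=T$.

The map $F$ is onto, because $w\in F_w(B(w,1))$. To see that it is injective, suppose $F(y)=F(y')$. Write $y=ag_w$ and $y'=a'g_{w'}$, with $a\in B(w,2)$ and $a'\in B(w',2)$. Then $F_w(a)=F_{w'}(a')$, so $\dist(w,w')\leq5$ and $F_{w'}(a')=F_{w'}(az_{ww'})$. The chart $F_{w'}$ is $C^1$-close to the identity and hence injective. So $a'=az_{ww'}$, that is, $y'=y$.

Since $z_{\gamma w,\gamma w'}=z_{ww'}$, the element $\zeta(\gamma)=g_{\gamma w}^{-1}g_w$ does not depend on $w$. It defines a homomorphism $\zeta:\tGa\to\tZ$, and
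\[
F\big(\gamma y\zeta(\gamma)^{-1}\big)=F_{\gamma w}(\gamma yg_w^{-1})=\gamma F(y).
\]
So $F$ conjugates the twisted action of $\tGa$ to its action by left translations. The twisted action is therefore free and properly discontinuous, and $F$ descends to the required diffeomorphism $\cX_\zeta\to\cX$.\qed

\subsection{Proof of Theorem \ref{th:main}}
By Lemma \ref{le:cent}, $\tZ$ is simply connected and nilpotent. If $\zeta$ is nontrivial, consider the last term of the lower central series that contains its image. Dividing by the next term gives a nonzero homomorphism from $\tGa$ to a vector group. This is impossible if $\Hom(\tGa,\RR)=H^1(\cX,\RR)=0$. In that case $\zeta$ is trivial and $\cX_\zeta=\cX$.

Every simple ideal of $\g$ has real rank at least two, since it contains a copy of $\fs_1\oplus\fs_2$. Hence $\tG$ has property (T) \cite[Theorem 3.5.4]{BHV}. If $\Gamma$ is a lattice, then $\tGa$ is a lattice in $\tG$. So it has property (T) and finite abelianization \cite[Theorem 1.7.1 and Corollary 1.3.6]{BHV}, and $H^1(\cX,\RR)=0$.\qed

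\section{Proof of the corollaries and of Proposition \ref{po:sharp}}

\subsection{Proof of Corollary \ref{cor:horo}}
Take root vectors for the two strongly orthogonal roots in each simple ideal, and sum over the ideals. This gives a full friendly pair. It remains to check \eqref{eq:stable}, and we may complexify.

Suppose first that $\g$ is complex and simple. An abelian nilradical $\fn$ is attached to a simple root $\alpha$ that has coefficient one in the highest root $\vartheta$. By Kostant's theorem \cite{Kos}, $H^1(\fn,\g)$ is an irreducible module over the Levi factor. It is generated by the class of the cochain that sends the root vector of $\alpha$ to that of $s_\alpha\vartheta$ and kills the other root vectors. If $\alpha\perp\vartheta$, this cochain lies in the submodule $\Hom(\fn,\fn)$, and \eqref{eq:stable} follows.

By the extended Dynkin diagrams, the only other case is an end node in type $A$. There $\fn$ consists, up to duality, of matrices with image in a fixed line. It then contains no friendly pair. Indeed, $\fs_1$ would preserve the line $\operatorname{im}v=\operatorname{im}u$, whereas the image of $u$ contains no nonzero $\fs_1$-fixed vector.

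In general, $\g_\CC=\bigoplus\g_i$ and $\fa_\CC=\bigoplus\fn_i$, and each $\fn_i$ is its own centralizer in $\g_i$. By the K\"unneth formula,
\[
H^1(\fa_\CC,\g_i)=H^1(\fn_i,\g_i)\oplus\bigoplus_{j\neq i}\Hom(\fn_j,\fn_i).
\]
So \eqref{eq:stable} holds, and Theorem \ref{th:main} applies.\qed

\subsection{Proof of Corollary \ref{cor:weak}}
The block $\fa_1$ contains a full friendly pair. The element $\bx\in\fa$ acts semisimply on cochains and trivially on cohomology. So every cocycle is cohomologous to one with values in $\fz(\bx)=\mathfrak{sl}(n-1,\RR)\oplus\RR\bx$. By the K\"unneth formula,
\[
H^1(\fa,\fz(\bx))=H^1(\fa_1,\mathfrak{sl}(n-1,\RR))\oplus\Hom(\fa_1,\RR\bx)\oplus\Hom(\RR\bx,\fa).
\]
By the previous proof, all these classes are represented in $\Hom(\fa,\fa)$.\qed

\subsection{Proof of Proposition \ref{po:sharp}}
Let $\bx_1=\bx=\diag(1,1,1,1,-4)$ and $\bx_2=\diag(1,1,1,-4,1)$. Let $\Gamma$ be generated by $\gamma_1=\exp\bx_1$ and $\gamma_2=\exp\bx_2$.

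Suppose $E\in\fa$ is nonzero and $y\exp(E)y^{-1}=\gamma_1^{m_1}\gamma_2^{m_2}$. Then $E$ is semisimple, so $E\in\RR\bx$ and $\exp E$ has four equal eigenvalues. This forces $m_1m_2=0$ and $E=(m_1+m_2)\bx$, and then $y\exp(\bx)y^{-1}$ is $\gamma_1$ or $\gamma_2$. So every nontrivial stabilizer of $\alpha_\fa$ equals $\ZZ\bx$. Consequently, all nontrivial stabilizers coincide for any action conjugate to a linear time change of $\alpha_\fa$.

Use the Iwasawa decomposition $y=ank$, with $a$ diagonal. Put $f(y)=l(\log a)$, where $l$ is linear, $l(\bx_1)=1$ and $l(\bx_2)=0$. The form $df$ is invariant under left translation by the triangular group. So it descends to $\cX$ and has bounded derivatives. For small $t$, pull back $\fa$ by $y\mapsto y\exp(tf(y)\bx)$. This gives commuting vector fields on $\cX$,
\[
\tE_t(E)=E-\frac{t\,Ef}{1+t\,\bx f}\,\bx ,
\]
which tend to $E$ in every $C^\ell$ norm as $t\to0$.

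Choose $y_i$ with $y_i\exp(\bx)y_i^{-1}=\gamma_i$. The orbit of $\Gamma y_i$ under $\tE_t(\bx)=(1+t\,\bx f)^{-1}\bx$ is closed, with minimal period $1+t\,l(\bx_i)$. The stabilizers of the two points therefore meet $\RR\bx$ in $(1+t)\ZZ\bx$ and in $\ZZ\bx$. They differ for small $t\neq0$, so $\alpha_\fa$ is not locally rigid.\qed

\end{document}
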